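\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zb}{\overline{\mathbb{Z}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
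\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Hecke fields of wildly ramified eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Buzzard asked whether the $p$-adic coefficient fields of the eigenforms of a fixed level have bounded degree as the weight varies. We prove that they do for newforms on $\Gamma_0(N)$ when $p$ is odd and $p^3\mid N$. These newforms therefore have finitely many reductions mod $p^n$, and we show that there are $O(p^{2n})$ of them. We prove the same boundedness for Hilbert newforms over any totally real field, at any prime $p$ that divides the level sufficiently, and for conjugate self-dual forms on $\GL_d$ with regular wild ramification and weights close to symmetric powers. Nothing is assumed about residual representations.
\end{abstract}

\section{Introduction}

We fix a prime $p$, an algebraic closure $\Qb$ of $\Q_p$ with completion $\Cp$, and an isomorphism $\Qb\cong\mathbb{C}$. The valuation $v_p$ satisfies $v_p(p)=1$. As in \cite{CKW13}, to reduce mod $p^n$ is to pass to the ring
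\[ \Zb/\{x : v_p(x)>n-1\}, \]
and a strong eigenform mod $p^n$ is the reduction of a normalised eigenform of characteristic $0$. The Hecke field $K_f$ of a newform $f$ is the field generated over $\Q_p$ by its coefficients.

A given level carries only finitely many eigenforms mod $p$ (\cite{Joc82}), so all of them can be found by computing in bounded weight. The main problem in the weight aspect of the theory mod $p^n$ is to decide whether this persists for $n\geq 2$. For the widest class of eigenforms considered in \cite{CKW13}, Rustom showed that it does not.

\begin{theorem}[\cite{Rus17}]
Let $p\geq 13$, $p\mid N$ and $n\geq 2$. The weight filtrations of the dc-weak eigenforms mod $p^n$ of level $N$ are unbounded.
\end{theorem}

His examples have coefficients in more and more ramified rings. Whether such coefficients can occur in characteristic $0$ is part of the following question.

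\begin{question}[Buzzard, \cite{Buz05}, Question 4.4]\label{q}
Is $[K_f:\Q_p]$ bounded when $f$ runs over the newforms of a fixed level and of all weights?
\end{question}

Kiming, Rustom and Wiese (\cite{KRW16}) conjectured that a fixed level carries only finitely many strong eigenforms mod $p^n$, and showed that this would follow from a positive answer to Question \ref{q}. Both problems were posed for levels prime to $p$. The systems of eigenvalues of level $1$ were shown to be finite in number mod $128$ in \cite{Rus19}.

Like \cite{Rus17}, this paper concerns levels divisible by $p$. The closest results there deal with wildly ramified principal series of $\GL_2(\Q_p)$ and come from the study of slopes. Liu, Wan and Xiao (\cite{LWX17}) proved that, for definite quaternion algebras over $\Q$, the slopes near the boundary of weight space form finitely many arithmetic progressions. More recently, An (\cite{An26}) showed that the components of the corresponding crystabelline deformation rings have multiplicity at most $2$, if $p\geq 11$ and the residual representation is reducible and very generic. Slopes give no information about newforms on $\Gamma_0(N)$ with $p^2\mid N$, all of which have $a_p=0$. Our first result is the following.

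\begin{theorem}\label{thmA}
Suppose that $p$ is odd and $p^3\mid N$.
\begin{enumerate}
\item[(a)] There is a finite extension of $\Q_p$ that contains the coefficients of every newform on $\Gamma_0(N)$, of every weight.
\item[(b)] These newforms have $O(p^{2n})$ distinct reductions mod $p^n$. In particular, each of them is congruent mod $p^n$ to a newform on $\Gamma_0(N)$ whose weight is bounded in terms of $N$, $p$ and $n$.
\end{enumerate}
\end{theorem}

The proof works over other fields and in any rank. For $u>0$, let $G^u\subset G_{\Q_p}$ be the ramification subgroup in the upper numbering.

\begin{definition}
Let $K/\Q_p$ be finite, and let $V$ be a potentially semistable $\Qb$-representation of $G_K$ of dimension $d$ and inertial type $\tau$.
\begin{enumerate}
\item[1)] We call $V$ and $\tau$ \emph{wildly regular} if there is $u>0$ such that $G^u\subset G_K$ and $\tau|_{G^u}$ is a sum of $d$ distinct characters.
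\item[2)] We say that $V$ has \emph{spread at most $b$} if, for each embedding $\sigma:K\to\Qb$, some $d-1$ of the $\sigma$-Hodge--Tate weights of $V$ lie in an interval of length $b$.
\end{enumerate}
\end{definition}

If $K/\Q_p$ is tame, 1) holds as soon as wild inertia acts through $d$ distinct characters. For $d=2$, condition 2) is empty. In general it allows the weights $\operatorname{Sym}^k$ for all $k$, their twists and duals, and all weights at a bounded distance from these.

Let $F$ be totally real or CM, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_d(\A_F)$. We write $\rho_\pi$ for its $p$-adic Galois representation, and $K_\pi$ for the field generated over $\Q_p$ by its unramified Hecke eigenvalues away from $p$, or equivalently by the traces of $\rho_\pi$. We say that $\pi$ has level $U$ if it has a non-zero vector fixed by the compact open subgroup $U\subset\GL_d(\A_F^\infty)$.

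\begin{theorem}\label{thmB}
Let $F$ be totally real, let $p$ be any prime, and let $d=2$.
\begin{enumerate}
\item[(a)] For each $U$, one finite extension of $\Q_p$ contains $K_\pi$ for all $\pi$ of level $U$ such that $\rho_\pi$ is wildly regular at the places above $p$.
\item[(b)] There is an integer $a=a(F,p)$ with the following property. If $\mathfrak p^a\mid\mathfrak n$ for all $\mathfrak p\mid p$, then one finite extension of $\Q_p$ contains the Hecke fields of all Hilbert newforms of regular algebraic weight on $\Gamma_0(\mathfrak n)$. If $p$ is odd and at most tamely ramified in $F$, one can take $a=3$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmC}
Let $F$ be an imaginary CM field, and fix $p$, $d$, $U$ and $b$. One finite extension of $\Q_p$ contains $K_\pi$ for all conjugate self-dual $\pi$ of level $U$ such that $\rho_\pi$ is irreducible over $F(\mu_{p^\infty})$, and is wildly regular of spread at most $b$ at the places above $p$.
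\end{theorem}

In both theorems it follows that the systems of Hecke eigenvalues have finitely many reductions mod $p^n$, for every $n$. Wild ramification is essential to the method. We prove nothing about levels prime to $p$, and so nothing about the oldforms coming from them.

The idea of the proof is to attach to each eigenform some integers which, like its weight, depend analytically on its Galois representation. We first place all the representations in one affinoid family. We then restrict its $(\varphi,\Gamma)$-module to a small disc on which $G^u$ acts. On the boundary circle of this disc, the distinct characters of $G^u$ split the module into connections of rank one, uniformly in the weight. The residues of these connections, which we call exponents, are analytic functions on the family, and they are integers at the eigenforms. The residue theorem shows that a first-order deformation with constant weights and exponents is de Rham. By the vanishing of adjoint Selmer groups (\cite{NT23}, \cite{Tho22}), such a deformation is trivial. A uniform finiteness theorem for subanalytic sets then bounds the number of systems of eigenvalues with given weights and exponents. Galois conjugation fixes integers, so this bounds the number of conjugates of an eigenform.

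The argument of Lemma \ref{modp} is that of Calegari and Emerton (\cite{CE04}), also used in \cite{KRW16}. The comparison of a group action with the Taylor series of a connection, used in Proposition \ref{split}, is familiar from $p$-adic $q$-difference equations (\cite{AD04}). The uniform finiteness statement is deduced in the Appendix from a theorem of Lipshitz and Robinson.

\section{Bounded families of Galois representations}

Let $F$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$.

\begin{definition}
A set $\RR$ of continuous representations $\rho:G_{F,S}\to\GL_d(\Qb)$ is \emph{bounded mod $p$} if there is an integer $c$ such that, for each $\rho\in\RR$, the coefficients of the characteristic polynomials of the $\rho(g)$ generate a subring of $\Zb/p\Zb$ with at most $c$ elements.
\end{definition}

\begin{lemma}\label{modp}
Let $F$ be totally real or CM. The representations $\rho_\pi$, with $\pi$ of a fixed level $U$ and of any weight, are bounded mod $p$.
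\end{lemma}

\begin{proof}
Shrink $U$ so that it is neat and $U_p$ is trivial mod $p$, and enlarge $S$ so that $U$ is hyperspecial outside $S$. Let $X_U$ be the associated locally symmetric space, and $\mathbb{T}$ the $\Z_p$-algebra of abstract Hecke operators away from $S$. The annihilator $I\subset\mathbb{T}$ of the finite group $H^*(X_U,\F_p)$ has finite index.

The eigenvalues of $\pi$ occur in $H^*(X_U,\mathcal V)\otimes\Qb$, where $\mathcal V$ is an algebraic representation over the integers of a finite extension of $\Q_p$ (\cite{Clo90}, \S3.5). The local system $\mathcal V/p$ is constant, so there is a $\mathbb{T}$-linear injection
\[ H^*(X_U,\mathcal V)/p\hookrightarrow H^*(X_U,\F_p)\otimes_{\F_p}\mathcal V/p. \]
Hence $I$ maps $H^*(X_U,\mathcal V)$ into $pH^*(X_U,\mathcal V)$, and the eigenvalues of elements of $I$ lie in $p\Zb$. The Hecke eigenvalues of $\pi$ therefore generate a quotient of $\mathbb{T}/I$ in $\Zb/p\Zb$. By Chebotarev's theorem, this ring contains the coefficients of all characteristic polynomials of $\rho_\pi$.
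\end{proof}

For a reduced affinoid algebra $A$, we write $\|\cdot\|$ for the supremum norm and $A^\circ$ for its unit ball.

\begin{proposition}\label{family}
Suppose that $\RR$ is bounded mod $p$, and conjugate each $\rho\in\RR$ into $\GL_d(\Zb)$ in any way. Then there are a topologically finitely generated quotient $G$ of $G_{F,S}$, a reduced affinoid $X=\Sp A$ over $\Q_p$, and a continuous representation $G\to\GL_d(A^\circ)$ such that each $\rho\in\RR$ is its specialisation at a point $x_\rho\in X(\Qb)$. The points $x_\rho$ are Zariski dense in $X$.
\end{proposition}

\begin{proof}
The semisimplified reductions of the $\rho\in\RR$ can be realised over fields with at most $c$ elements. By the Hermite--Minkowski theorem, the intersection $G_1$ of their kernels is open, and its maximal pro-$p$ quotient $P$ is finitely generated. Each $\rho(G_1)$ is pro-$p$, so each $\rho$ factors through $G=G_{F,S}/\ker(G_1\to P)$.

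Let $g\in P$. The coefficients of $\det(T-\rho(g))-(T-1)^d$ are nilpotent in a subring of $\Zb/p\Zb$ with at most $c$ elements, so they have valuation at least $1/c$. Thus $(\rho(g)-1)^d\equiv 0$ modulo $p^{1/c}$. If $q\geq d$ is a power of $p$, we get $\rho(g^q)\equiv 1$ modulo $p^{1/c}$. The closed subgroup $P'$ generated by the $q$-th powers in $P$ is open, by the solution of the restricted Burnside problem (\cite{Zel91}).

Let $\Phi$ be a free group of finite rank $l$ that maps onto a dense subgroup of $G$. The preimage $\Phi'$ of $P'$ has finite index, so it is finitely generated. Let $X_0\subset\GL_d^{\,l}$ be the affinoid of representations of $\Phi$ by integral matrices for which the generators of $\Phi'$ are congruent to $1$ modulo $p^{1/c}$. Each $\rho$ gives a point $x_\rho$ of $X_0$.

Let $\mathcal K_j\subset\GL_d(\OO(X_0)^\circ)$ be the subgroup defined by $\|g-1\|\leq p^{-j/c}$. The tautological representation maps $\Phi'$ into $\mathcal K_1$, and each $\mathcal K_j/\mathcal K_{j+1}$ is abelian of exponent $p$. So the image of $\Phi$ modulo $\mathcal K_j$ is finite for every $j$, and the representation extends continuously to the profinite completion $\widehat\Phi$. Let $X$ be the reduced Zariski closure of the $x_\rho$. The kernel of $\widehat\Phi\to G$ acts trivially at every $x_\rho$, hence over $X$.
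\end{proof}

\section{$(\varphi,\Gamma)$-modules on ramification discs}

In this section and the next, $K/\Q_p$ is finite, $X=\Sp A$ is a reduced affinoid, and $V$ is a continuous representation $G_K\to\GL_d(A^\circ)$. We fix a wildly regular type $\tau$, and $u>0$ with
\[ G^u\subset G_K,\qquad \tau|_{G^u}=\alpha_1\oplus\dots\oplus\alpha_d,\qquad \alpha_i\neq\alpha_j\ \text{ for } i\neq j. \]
Let $\Sigma\subset X(\Qb)$ be a set of points $x$ at which $V_x$ is potentially semistable of type $\tau$. No bound is imposed on their Hodge--Tate weights.

Let $L\supset K$ be a finite Galois extension of $\Q_p$ such that $\tau$ is trivial on the inertia group of $L$. Put $L_m=L(\mu_{p^m})$ and $L_\infty=\bigcup_m L_m$. We use the following facts from \cite{Ber02}, \S\S2--5.

For $r$ large, $\BB^r=\BB^{\dagger,r}_{\mathrm{rig},L}$ is the ring of analytic functions on an annulus $r'\leq|T|<1$ over the maximal unramified subfield of $L_\infty$. It has an action of $\Gal(L_\infty/K)$ and contains Fontaine's element $t$. The derivative $\nabla$ of this action commutes with $\Gal(L_\infty/K)$, and
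\[ \nabla t=t,\qquad \nabla T\in t\,(\BB^r)^\times. \]
The zeros of $t$ form one closed point for each large $m$. The completion at this point is equivariantly isomorphic to $L_m[\![t]\!]$, and the value of $T$ there is a uniformiser $\varpi_m$ of $L_m$.

After enlarging $L$ and $r$, the family $V$ has a $(\varphi,\Gamma)$-module $D=D^r$ that is free of rank $d$ over $A\,\widehat\otimes\,\BB^r$ (\cite{BC08}, \S4.2, and \cite{KPX14}, \S2.2). It carries commuting actions of $\Gal(L_\infty/K)$ and $\nabla$, it satisfies $\varphi^*D^r\cong D^{pr}$, and its formation commutes with base change in $A$. A specialisation of $V$ to a finite $\Q_p$-algebra is de Rham if and only if the corresponding specialisation of $L_m(\!(t)\!)\otimes D$ has a basis killed by $\nabla$ (\cite{Ber02}, \S5.3). The eigenvalues of $\nabla$ on $L_m\otimes D$ are then its Hodge--Tate weights.

We need Berger's comparison isomorphism on an annulus that does not depend on the point of $\Sigma$.

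\begin{lemma}\label{compare}
For every $x\in\Sigma$, the restriction of $V_x$ to $G_L$ is crystalline, and
\[ D_x[1/t]=\BB^r[1/t]\otimes_{L_0}D_{\mathrm{cris}}(V_x|_{G_L}) \]
compatibly with the action of $\Gal(L_\infty/K)$. Here $L_0$ is the maximal unramified subfield of $L$.
\end{lemma}

\begin{proof}
The monodromy operator is nilpotent and commutes with $\tau(G^u)$, so it is zero. By \cite{Ber02}, \S3.2, the stated equality holds once $r$ is replaced by $p^jr$, for some $j$ depending on $x$. For $s\geq r$, the left inverse $\psi$ of $\varphi$ maps $D_x^{ps}[1/t]$ into $D_x^{s}[1/t]$. Since $\varphi$ is bijective on $D_{\mathrm{cris}}$, we get $D_{\mathrm{cris}}=\psi^j(D_{\mathrm{cris}})\subset D_x^r[1/t]$. The same applies to the dual of $V_x$. So the comparison matrix and its inverse both have entries in $\BB^r[1/t]$.
\end{proof}

Fix a large $m$ and put $\varpi=\varpi_m$. Let $H$ be the image of $G^u$ in $\Gal(L_m/K)$. The $\alpha_i$ are characters of $H$. We extend scalars to a finite extension $E\subset\Qb$ of $\Q_p$ containing $L_m$, a square root of $\varpi$, and the values of the $\alpha_i$. Then $E\otimes_{\Q_p}\BB^r$ is the ring of functions on a finite disjoint union of annuli over $E$. Each embedding $\xi:L_m\to E$ gives a simple zero $\zeta_\xi$ of $t$, with $T(\zeta_\xi)=\xi(\varpi)$. We have $(gf)(\zeta_\xi)=f(\zeta_{\xi g})$ for every function $f$ and every $g\in\Gal(L_\infty/K)$.

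\begin{lemma}\label{disc}
For each $\xi$ there is a closed disc $B=\Sp E\langle z\rangle$ in these annuli, with $z(\zeta_\xi)=0$, such that:
\begin{enumerate}
\item[(a)] the zeros of $t$ on $B$ are the points $\zeta_{\xi h}$ with $h\in H$, and they all satisfy $|z|<1$;
\item[(b)] $G^u$ preserves $B$, and $\|g(z)-z\|<1$ for all $g\in G^u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upper numbering is compatible with quotients. So there is an integer $j\geq1$ such that $H$ consists of the elements $g$ of the inertia group of $L_m/\Q_p$ with $|g\varpi-\varpi|\leq|\varpi|^{j+1}$. In the annulus containing $\zeta_\xi$, let
\[ B=\{|T-\xi\varpi|\leq|\varpi|^{j+1/2}\}\ \subset\ B'=\{|T-\xi\varpi|<|\varpi|\}, \]
and let $z$ be a multiple of $T-\xi\varpi$ of norm $1$ on $B$. The zeros of $t$ in this annulus with $|T|=|\varpi|$ are the $\zeta_{\xi g}$ with $g$ in the inertia group. This gives (a).

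Let $g\in G^u$. The function $g(T)$ has no zero on $B'$, and its value at the centre is $\xi(g\varpi)$. Hence $|g(T)-\xi(g\varpi)|<|\varpi|$ on $B'$, so $g$ maps $B'$ to itself, as does $g^{-1}$. An automorphism of an open disc is an isometry. By (a), $g$ therefore preserves $B$, and $g(z)\equiv a_gz$ modulo the maximal ideal of $\OO_E$. The map $g\mapsto a_g$ is a homomorphism from a pro-$p$ group to a finite group of order prime to $p$, so it is trivial.
\end{proof}

For each $\sigma:K\to E$ we choose one $\xi$ extending $\sigma$, and its disc $B$. We suppress $\sigma$ from the notation when we can. Let $M$ be the restriction of $D$ to $X\times B$, a free $A\langle z\rangle$-module. The operator $\delta=(\nabla z)^{-1}\nabla$ on $M[1/t]$ lifts $d/dz$, and the connection
\[ y\longmapsto \delta(y)\,dz=\nabla(y)\,dt/t \]
commutes with $G^u$. For $x\in\Sigma$ with values in a finite extension $\kappa$ of $E$, Lemma \ref{compare} gives
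\begin{equation}\label{triv}
M_x[1/t]=\kappa\langle z\rangle[1/t]\otimes_\kappa W_x,
\end{equation}
where $W_x$ is killed by $\delta$ and has a basis $w_1,\dots,w_d$ with $g(w_i)=\alpha_i(g)w_i$ for $g\in G^u$.

Let $C\subset B$ be the circle $|z|=1$, and $M_C$ the restriction of $M$ to $X\times C$. The function $t$ is a unit on $C$, so $\delta$ acts on $M_C$.

\section{Exponents and de Rham deformations}

The vectors $w_i$ need not vary analytically with $x$. We now show that, over $C$, the lines they span do.

\begin{proposition}\label{split}
The set $\Sigma$ is covered by finitely many reduced affinoids $Y$ over $E$, each Zariski closed in an affinoid subdomain of $X$, with the following property. Over $Y$, and for each $\sigma$, the module $M_C$ has a basis $m_1,\dots,m_d$ such that
\[ \delta m_i=a_im_i\quad\text{with}\quad a_i\in\OO(Y)\langle z,z^{-1}\rangle, \]
and $m_i$ specialises to a multiple of $w_i$ at every $x\in\Sigma\cap Y$.
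\end{proposition}

\begin{proof}
It suffices to treat one $\sigma$ at a time. Fix a basis of $M$, and let $G_j$ be the matrix expressing the images of the basis vectors under $\delta^j/j!$ on $C$. By \eqref{triv}, at $x\in\Sigma$ we have $G_j(x)=Q^{-1}Q^{(j)}/j!$ for some $Q\in\GL_d(\kappa\langle z,z^{-1}\rangle)$. The Dwork--Robba estimate (\cite{DGS94}, Chapter IV, \S3) says that, for any such $Q$ and all $j\geq1$,
\[ \|Q^{-1}Q^{(j)}/j!\|\leq j^{d-1}\max_{0\leq i<d}\|Q^{-1}Q^{(i)}\|. \]
Hence $\|G_j(x)\|\leq c_0\,j^{d-1}$, where $c_0\geq 1$ is a power of $p$ that does not depend on $x\in\Sigma$.

Choose a lift $g_h\in G^u$ of each $h\in H$, and let $\eta=\max_h\|g_h^{-1}(z)-z\|$. By Lemma \ref{disc}, $\eta<1$. As $|J!|^{1/J}$ tends to $p^{-1/(p-1)}$, there is a power $J$ of $p$ with
\begin{equation}\label{conv}
\eta\,\bigl(c_0J^{d-1}|J!|\bigr)^{1/J}<p^{-1/(p-1)}.
\end{equation}
Let $X'\subset X$ be the locus where all Laurent coefficients of $G_1,\dots,G_J$ have absolute value at most $c_0J^{d-1}$. All but finitely many of these conditions hold on the whole of $X$, so $X'$ is an affinoid subdomain, and it contains $\Sigma$. By the Leibniz rule, $\delta^J$ has operator norm at most $c_0J^{d-1}|J!|$ on $M_C$ over $X'$. Together with \eqref{conv} and $|j!|\geq p^{-j/(p-1)}$, this shows that
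\[ \Psi_h(y)=\sum_{j\geq0}\frac{(g_h^{-1}(z)-z)^j}{j!}\,\delta^j(g_hy) \]
converges over $X'$ for all $y\in M_C$. By Taylor's formula, $\Psi_h$ is linear over $\OO(X'\times C)$. At $x\in\Sigma$ it sends $w_i$ to $\alpha_i(h)w_i$. Put
\[ e_i=\frac1{|H|}\sum_{h\in H}\alpha_i(h)^{-1}\Psi_h. \]
At the points of $\Sigma$, the $e_i$ are the projections onto the lines spanned by the $w_i$. So over the reduced Zariski closure $X''$ of $\Sigma$ in $X'$, they are orthogonal idempotents of trace $1$, with sum $1$, that commute with $\delta$.

It remains to trivialise the line bundles $e_iM_C$. Let $x$ be a point of the Berkovich space of $X''$. The ring $\mathcal H(x)\langle z,z^{-1}\rangle$ is principal, so the fibre of $M_C$ at $x$ has a vector $y$ and a linear form $\lambda$ with $\lambda(e_iy)=1$. Approximate their coordinates by Laurent polynomials with coefficients defined near $x$. Then $\|\lambda(e_iy)-1\|<1$ over a neighbourhood of $x$, cut out by a rational subdomain of $X'$, and $m_i=e_iy$ generates $e_iM_C$ there. By compactness, finitely many such neighbourhoods cover $X''$.
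\end{proof}

From now on we work over one such $Y$, and $e_i$ denotes the projection onto the line spanned by $m_i$. For a differential on $C$, let $\Res_C$ be the coefficient of $dz/z$.

\begin{definition}
The \emph{exponents} at $\sigma$ are the functions $s_i=\Res_C(a_i\,dz)\in\OO(Y)$. The \emph{Sen polynomial} at $\sigma$ is the characteristic polynomial of $\nabla$ on $M/zM$. We denote by $\mathbf s$ the tuple formed by $s_1,\dots,s_{d-1}$ and the coefficients of the Sen polynomial, for all $\sigma$.
\end{definition}

\begin{lemma}\label{integer}
At every $x\in\Sigma\cap Y$, all coordinates of $\mathbf s(x)$ lie in $\Z$.
\end{lemma}

\begin{proof}
The roots of the Sen polynomial are the $\sigma$-Hodge--Tate weights. For the exponents, write $m_i=fw_i$ with $f$ a unit on $C$. Then $f=cz^s(1+f_1)$ with $c\in\kappa^\times$, $s\in\Z$ and $\|f_1\|<1$. Hence $s_i(x)=\Res_C(df/f)=s$.
\end{proof}

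Let $x\in\Sigma\cap Y$, and let $\tilde x:\OO(Y)\to\kappa[\eps]$ be a tangent vector at $x$, where $\eps^2=0$. We mark specialisation at $\tilde x$ by a tilde. Lift the $w_j$ to a basis $\tilde w_j$ of $\widetilde M[1/t]$, and write
\[ \delta(\tilde w_j)\,dz=\eps\sum_i\omega_{ij}\,w_i. \]
The $\omega_{ij}$ are meromorphic differentials on $B$ with poles only at the zeros of $t$. A change of lifts changes them by exact differentials. So
\[ \mathcal N=\Res_{z=0}(\omega_{ij})\in\End(W_x) \]
is well defined, and can be computed from any lift of any basis of $W_x$ to the completion of $\widetilde M[1/t]$ at $z=0$.

\begin{lemma}\label{residue}\leavevmode
\begin{enumerate}
\item[(a)] If $\mathcal N=0$ for every $\sigma$, then $\widetilde V$ is de Rham.
\item[(b)] We have $s_i(\tilde x)=s_i(x)+\eps\,|H|\tr(e_i\mathcal N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\mathcal N=0$, the $\omega_{ij}$ have primitives in $\kappa(\!(t)\!)$, so the completion of $\widetilde D[1/t]$ at $\zeta_\xi$ has a horizontal basis. The group $\Gal(L_\infty/K)$ permutes transitively the embeddings of $L_m$ that extend $\sigma$. So the same holds at $\zeta_\xi$ for all $\xi$, which is the criterion for $\widetilde V$ to be de Rham.

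(b) For $g\in G^u$, the vectors $\alpha_j(g)^{-1}g(\tilde w_j)$ are also lifts of the $w_j$, and the diagonal entries of their matrix are the $g(\omega_{ii})$. So $g(\omega_{ii})-\omega_{ii}$ is exact. By Lemma \ref{disc}(a), $\omega_{ii}$ has the same residue at each of the $|H|$ zeros of $t$ on $B$, and the residue theorem gives
\[ \Res_C\omega_{ii}=|H|\tr(e_i\mathcal N). \]
The coefficient of $\tilde w_i$ in $\tilde m_i$ has the form $f(1+\eps\beta)$, where $f$ is as in Lemma \ref{integer} and $\beta$ is a function on $C$. The other coefficients are multiples of $\eps$. Comparing coefficients of $\tilde w_i$ in $\delta\tilde m_i=\tilde a_i\tilde m_i$ gives
\[ \tilde a_i\,dz=df/f+\eps(d\beta+\omega_{ii}). \]
Now apply $\Res_C$.
\end{proof}

Thus the exponents detect the diagonal of $\mathcal N$. When the spread is bounded, this is enough to detect all of $\mathcal N$.

\begin{proposition}\label{derham}
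Suppose that $V_x$ has spread at most $b$ for all $x\in\Sigma$. Let $Z\subset Y$ be a locally closed, reduced and irreducible affinoid in which $\Sigma\cap Z$ is Zariski dense. Then there is a dense Zariski open $Z^\circ\subset Z$ with the following property. If $x\in\Sigma\cap Z^\circ$ and $\tilde x$ is a tangent vector to $Z$ at $x$ with $\mathbf s(\tilde x)=\mathbf s(x)$, then $\widetilde V$ is de Rham.
\end{proposition}

\begin{proof}
We may take $b$ to be an integer. For $I\subset\{1,\dots,d\}$ put $e_I=\sum_{i\in I}e_i$. We choose $Z^\circ$ so that the following hold for each $\sigma$.
\begin{enumerate}
\item[(i)] The endomorphism $\nabla$ of $M/z^{b+1}M$ is killed by a monic polynomial whose coefficients are regular on $Z^\circ$ and whose discriminant does not vanish on $Z^\circ$.
\item[(ii)] For each $I$, if $t^be_I$ extends from $C$ to an endomorphism of $M_x$ at one point $x$ of $Z^\circ$, then it extends to an endomorphism of $M$ over $Z$.
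\end{enumerate}
For (i), take the product of the distinct irreducible factors of the characteristic polynomial over the function field of $Z$. By \eqref{triv}, $\nabla$ is semisimple on $M_x/z^{b+1}M_x$ for $x\in\Sigma$. So this product kills $\nabla$ on a dense set of points, hence identically. For (ii), the locus where $t^be_I$ extends is defined by the vanishing of the negative Laurent coefficients of its matrix. It is Zariski closed, and we remove it unless it is all of $Z$.

Let $x$ and $\tilde x$ be as in the statement, and fix $\sigma$. By Lemma \ref{residue}(a), we must show that $\mathcal N=0$.

We first find the shape of $\mathcal N$. The completion of $M_x$ at $z=0$ is a $\nabla$-stable lattice in $W_x(\!(t)\!)$. So it has a basis $t^{h_j}y_j$, where the $y_j$ form a basis of $W_x$ and the $h_j$ are the $\sigma$-Hodge--Tate weights. Lift it to a basis $t^{h_j}\tilde y_j$ of the completion of $\widetilde M$. Then
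\[ \nabla\tilde y_j=\eps\sum_i c_{ij}y_i\quad\text{with}\quad c_{ij}\in t^{h_i-h_j}\kappa[\![t]\!]. \]
By changing the lifts we can remove all non-constant terms of the $c_{ij}$. What remains is the matrix $(\mathcal N_{ij})$ of $\mathcal N$ in the basis $y_j$. In particular $\mathcal N_{ij}=0$ if $h_i>h_j$, and
\begin{equation}\label{normal}
\nabla(t^{h_j}\tilde y_j)=h_j\,t^{h_j}\tilde y_j+\eps\sum_i\mathcal N_{ij}\,t^{h_j-h_i}\,(t^{h_i}\tilde y_i).
\end{equation}
By (i) and Hensel's lemma, $\nabla$ acts on each generalised eigenspace of $\widetilde M/z^{b+1}\widetilde M$ by a scalar in $\kappa[\eps]$. So \eqref{normal} shows that $\mathcal N_{ij}=0$ when $i\neq j$ and $0\leq h_j-h_i\leq b$, and that $\mathcal N_{jj}$ depends only on the integer $h_j$. The Sen polynomial at $\tilde x$ has the roots $h_j+\eps\mathcal N_{jj}$ and equals the one at $x$, so $\mathcal N_{jj}=0$. We have proved that
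\begin{equation}\label{shape}
\mathcal N_{ij}=0\quad\text{unless}\quad h_j-h_i>b.
\end{equation}
In particular $\tr\mathcal N=0$. Since $s_1,\dots,s_{d-1}$ are constant along $\tilde x$, Lemma \ref{residue}(b) now gives
\begin{equation}\label{diag}
\tr(e_i\mathcal N)=0\quad\text{for } i=1,\dots,d.
\end{equation}

Order the weights so that $h_1,\dots,h_{d-1}$ lie in an interval of length $b$. If $h_d$ is neither the smallest nor the largest weight, then $\mathcal N=0$ by \eqref{shape}. Two cases remain.

If $h_d$ is the smallest weight, then $\mathcal N=\lambda(\cdot)\,y_d$ for a linear form $\lambda$. Let $I=\{i:e_iy_d\neq0\}$. By \eqref{diag}, $\lambda$ vanishes on the line $e_iW_x$ for each $i\in I$. Thus
\[ e_Iy_d=y_d,\qquad e_I\mathcal N=\mathcal N,\qquad \mathcal Ne_I=0. \]

If $h_d$ is the largest weight, then $\mathcal N=\lambda(\cdot)\,y$ for a vector $y$, where $\lambda$ is a linear form whose kernel is spanned by $y_1,\dots,y_{d-1}$. Let $I=\{i:\lambda e_i\neq0\}$. By \eqref{diag}, $e_iy=0$ for each $i\in I$. Thus
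\[ \lambda e_I=\lambda,\qquad \mathcal Ne_I=\mathcal N,\qquad e_I\mathcal N=0. \]

In both cases it suffices to show that $e_I$ commutes with $\mathcal N$. In the first case $e_I$ preserves the line spanned by $y_d$, and in the second it preserves the span of $y_1,\dots,y_{d-1}$. Either way, $t^be_I$ preserves the lattice spanned by the $t^{h_j}y_j$. So, as an endomorphism of $M_x[1/t]$, it has no pole at $z=0$. Since $e_I$ commutes with $G^u$, which permutes the zeros of $t$ transitively, $t^be_I$ has no pole on $B$. By (ii), $\tilde e_I$ extends to an endomorphism of $\widetilde M[1/t]$. This extension is horizontal, because it is so on $C$. Its matrix in the basis $\tilde w_j$ has the form $e_I+\eps Q$, where $Q$ is meromorphic on $B$ and
\[ dQ+[(\omega_{ij}),e_I]=0. \]
Taking residues at $z=0$ gives $[\mathcal N,e_I]=0$.
\end{proof}

\section{Hecke fields of bounded degree}

We return to a set $\RR$ of continuous representations $G_{F,S}\to\GL_d(\Qb)$.

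\begin{definition}
We call $\RR$ \emph{rigid} if the following holds for every $\rho\in\RR$ and every continuous deformation $\tilde\rho:G_{F,S}\to\GL_d(\kappa[\eps])$ of $\rho$. Suppose that $\tilde\rho$ is de Rham above $p$, and that its trace satisfies every relation $\sum_ic_i\tr(g_i)=0$, with $c_i\in\Q_p$ and $g_i\in G_{F,S}$, that holds for all members of $\RR$. Then $\tr\tilde\rho=\tr\rho$.
\end{definition}

\begin{theorem}\label{main}
Suppose that $\RR$ is rigid and bounded mod $p$. Suppose also that, at each place above $p$, its members are potentially semistable and wildly regular, with finitely many inertial types and with bounded spread. Then one finite extension of $\Q_p$ contains the traces of all members of $\RR$.
\end{theorem}

\begin{proof}
We may assume that the types are fixed. Take $G$ and $X$ from Proposition \ref{family}, and let $\Sigma=\{x_\rho:\rho\in\RR\}$. Choose topological generators of $G$. The positive words in them are dense in $G$, and the traces of these words generate a finitely generated $\Q$-subalgebra of $\OO(X)$ (\cite{Pro76}). Let $\theta_1,\dots,\theta_e$ generate it. The field of traces of $\rho$ is then $\Q_p(\theta_1(x_\rho),\dots,\theta_e(x_\rho))$. Since $\Q_p$ has finitely many extensions of each degree, it suffices to bound the degrees of the $\theta_j(x)$ for $x\in\Sigma$.

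Apply Proposition \ref{split} at each place above $p$ in turn. This covers $\Sigma$ by finitely many affinoids $Y$ over a finite extension $E$ of $\Q_p$. On each of them, let $\mathbf s$ collect the functions attached to all the places above $p$. We prove the bound on $\Sigma\cap Z$ for every Zariski closed $Z\subset Y$, by Noetherian induction. We may assume that $Z$ is reduced and irreducible, and that $\Sigma\cap Z$ is Zariski dense in it.

By Proposition \ref{derham}, at a Zariski dense set of points $x\in\Sigma\cap Z$, every tangent vector to $Z$ killed by $d\mathbf s$ gives a deformation $\tilde\rho$ that is de Rham above $p$. A trace relation that holds on $\RR$ holds on $X$, hence for $\tilde\rho$. By rigidity, the tangent vector is killed by all the $d\theta_j$. Lemma \ref{uniform} now gives a dense Zariski open $Z^\circ\subset Z$, defined over $E$, and an integer $\nu$ such that each $\theta_j$ takes at most $\nu$ values on each fibre of $\mathbf s$ in $Z^\circ(\Cp)$.

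Let $x\in\Sigma\cap Z^\circ$ and $\gamma\in\Gal(\Qb/E)$. Then $\gamma x\in Z^\circ$, and
\[ \mathbf s(\gamma x)=\gamma(\mathbf s(x))=\mathbf s(x) \]
by Lemma \ref{integer}. So $\theta_j(x)$ has at most $\nu$ conjugates over $E$. The remaining points of $\Sigma\cap Z$ lie in $Z\setminus Z^\circ$, to which the induction hypothesis applies.
\end{proof}

The automorphic representations in Theorems \ref{thmB} and \ref{thmC} satisfy local--global compatibility away from $p$ (\cite{Car12}), and above $p$ at least up to semisimplification (\cite{BLGGT14}). This suffices at a wildly regular place, where the monodromy operator vanishes. It has two consequences. First, only finitely many inertial types occur at a given level. Second, since each $\pi_v$ is generic, a first-order deformation of $\rho_\pi$ that is de Rham above $p$ defines a class in the Bloch--Kato Selmer group $H^1_f(F,\ad\rho_\pi)$; see \cite{All16}, Remark 1.2.9, and \cite{NT23}, \S1.

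\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{modp} and Theorem \ref{main}, we only need to check rigidity. Take $S$ stable under complex conjugation $c$, and let $\chi$ be the cyclotomic character. All our representations satisfy
\[ \tr\rho(cgc)=\chi(g)^{1-d}\tr\rho(g^{-1}). \]
If a deformation $\tilde\rho$ of $\rho=\rho_\pi$ satisfies these relations, then $\tilde\rho^{\,c}\cong\tilde\rho^\vee\otimes\chi^{1-d}$, because $\rho$ is absolutely irreducible (\cite{Car94}). So its class is fixed by $c$, for the usual extension of $\ad\rho$ to the Galois group of the maximal totally real subfield $F^+$. If $\tilde\rho$ is also de Rham above $p$, its class lies in
\[ H^1_f(F,\ad\rho)^{c=1}=H^1_f(F^+,\ad\rho). \]
Thorne (\cite{Tho22}, Theorem 6.1) proved that this group vanishes when $\rho$ is irreducible over $F(\mu_{p^\infty})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(a)]
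If $\pi$ does not have complex multiplication, then $H^1_f(F,\ad\rho_\pi)=0$ by the theorem of Newton and Thorne (\cite{NT23}). These $\rho_\pi$ therefore form a rigid set, and Theorem \ref{main} applies.

The other $\rho_\pi$ are induced from algebraic Hecke characters, of bounded conductor, of finitely many quadratic extensions of $F$. The algebraic Hecke characters of a given field and modulus form a finitely generated group. So their $p$-adic avatars all take values in one finite extension of $\Q_p$.
\end{proof}

Theorem \ref{thmB}(b) follows from (a) and the next lemma.

\begin{lemma}\label{conductor}
Let $K/\Q_p$ be finite. There is an integer $a$ such that every two-dimensional Weil--Deligne representation of $K$, with unramified determinant and with conductor exponent at least $a$, has wildly regular inertial type $\tau$. If $p$ is odd and $K/\Q_p$ is tame, one can take $a=3$.
\end{lemma}

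\begin{proof}
Suppose first that $p$ is odd and $K/\Q_p$ is tame, so that $K$ and $\Q_p$ have the same wild inertia group. If the conductor exponent is at least $3$, the image of this group is a non-trivial finite $p$-subgroup of $\mathrm{SL}_2$. It acts by $\alpha\oplus\alpha^{-1}$ with $\alpha^2\neq1$. For small $u>0$, the group $G^u$ has the same image.

In general, the semisimplified Weil representation is either a sum of characters or has finite solvable projective image. So it becomes a sum of characters $\alpha\oplus\alpha'$ over an extension $K'/K$ of degree at most $24$. There are finitely many such $K'$, and we choose $u>0$ with $G^u\subset G_{K'}$ for all of them. If $\alpha=\alpha'$ on $G^u$, then $\alpha^2=1$ on $G^u$. By local class field theory, the image of $G^u$ in $\OO_{K'}^\times$ is open, and so is its subgroup of squares. Hence $\alpha$ has bounded conductor, and so does $\tau$.
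\end{proof}

Taking $F=\Q$ gives Theorem \ref{thmA}(a), since the coefficients $a_\ell\in\{0,\pm\ell^{k/2-1}\}$ at the primes $\ell\mid N$ are rational.

\begin{remark}
For $p$ odd and $K/\Q_p$ tame, a two-dimensional type is wildly regular unless wild inertia acts by scalars. So Theorem \ref{thmB}(a) covers all newforms on $\Gamma_1(N)$ of weight at least $2$, except the twists of newforms whose type at $p$ is tame. Also, self-duality is not needed in Theorem \ref{main}. That theorem applies to general $\pi$ over CM fields whenever its local hypotheses and the vanishing of the adjoint Selmer group are known; see \cite{AHTW26} for recent results on the latter.
\end{remark}

\section{How many strong eigenforms are there?}

Theorem \ref{thmA}(a) already shows that there are finitely many reductions mod $p^n$. To count them, we use the fact that two integers, the weight and one exponent, determine a newform up to bounded ambiguity.

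\begin{proof}[Proof of Theorem \ref{thmA}(b)]
The newforms with complex multiplication come from finitely many groups of Hecke characters, each finitely generated of rank $2$. They contribute $O(p^{2n})$ classes. Let $\RR$ be the set of Galois representations of the other newforms.

Each $\rho\in\RR$ can be realised over an extension of degree at most $2$ of its field of traces. By (a), we may therefore assume that all of them take values in $\GL_2(\OO_{E'})$ for one finite extension $E'/\Q_p$. Run the proof of Theorem \ref{main} with these models. If $g_1,\dots,g_l$ are the chosen generators of $G$, take $\theta=(\theta_j)$ to consist of the determinants of the $g_i$ and the traces of the products $g_{i_1}\cdots g_{i_j}$ with $i_1<\dots<i_j$. By the Cayley--Hamilton identity, the trace of every positive word is a polynomial in $\theta$ with integer coefficients. So $\theta(x_\rho)$ modulo $p^n\OO_{E'}$ determines $\tr\rho$ and $\det\rho$ modulo $p^n\OO_{E'}$.

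The proof covers $\Sigma$ by finitely many sets $Z^\circ$, on each of which $\theta$ takes finitely many values on each fibre of $\mathbf s$. One Hodge--Tate weight of each $\rho$ is $0$, so the constant term of the Sen polynomial vanishes identically. We may thus regard $\mathbf s$ as a map to $\A^2$. Enlarge $E'$ to contain $E$, and put
\[ \Omega=\{x\in Z^\circ(E'):\mathbf s(x)\in\Z_p^2\}\ \supset\ \Sigma\cap Z^\circ. \]
After a choice of $\Z_p$-basis of $\OO_{E'}$, this set is subanalytic over $\Q_p$ in the sense of \cite{DvdD88}. Its image under $(\mathbf s,\theta)$ has finite fibres over $\Z_p^2$, so $\theta(\Omega)$ is subanalytic of dimension at most $2$. A subanalytic subset of $\Z_p^j$ of dimension at most $2$ has $O(p^{2n})$ reductions modulo $p^n$ (\cite{DvdD88}, \S3, and \cite{Vey92}). So the pair $(\tr\rho,\det\rho)$ takes $O(p^{2n})$ values modulo $p^n\OO_{E'}$.

This pair determines the Euler factors at the primes $\ell\nmid N$, and it determines $\ell^{k-2}$ for every $\ell\neq p$. If $\ell^2\mid N$, then $a_\ell=0$. If $\ell$ exactly divides $N$, then $\ell\neq p$ and $a_\ell\in\Z$ satisfies $a_\ell^2=\ell^{k-2}$, which leaves two choices for $a_\ell$ modulo $p^n$. This proves the count. The weight bound follows by choosing one newform in each class.
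\end{proof}

\appendix
\section{Uniform finiteness in analytic families}

We use the following theorem of Lipshitz and Robinson (\cite{LR98}, Theorem 1.6). If $\mathcal S\subset\OO_{\Cp}^{\,j}\times\OO_{\Cp}$ is a rigid subanalytic set, then there is an integer $\nu$ such that every fibre $\mathcal S_a\subset\OO_{\Cp}$ is a Boolean combination of at most $\nu$ discs and points. Rigid subanalytic sets include all projections of sets defined by equations and inequations between strictly convergent power series.

\begin{lemma}\label{uniform}
Let $Z$ be a reduced irreducible affinoid over a finite extension $E$ of $\Q_p$. Let $\mathbf s:Z\to\A^j$ be a morphism and $\theta\in\OO(Z)$. Suppose that, at a Zariski dense set of points of $Z$, every tangent vector killed by $d\mathbf s$ is killed by $d\theta$. Then there are a dense Zariski open $Z^\circ\subset Z$ and an integer $\nu$ such that $\theta$ takes at most $\nu$ values on each fibre of $\mathbf s:Z^\circ(\Cp)\to\Cp^{\,j}$.
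\end{lemma}

\begin{proof}
Let $Z^\circ$ be a smooth dense Zariski open subset on which $d\mathbf s$ and $(d\mathbf s,d\theta)$ have constant rank. It contains one of the given points, so the two ranks are equal. By the constant rank theorem in characteristic $0$, each fibre of $\mathbf s$ in $Z^\circ(\Cp)$ is an analytic manifold with tangent spaces $\ker d\mathbf s$. Hence $\theta$ is locally constant on it. Since $\Cp$ is a separable metric space, $\theta$ takes at most countably many values on each fibre.

Rescale $\mathbf s$ and $\theta$ so that they are bounded by $1$. The image $\mathcal S$ of $Z^\circ(\Cp)$ under $(\mathbf s,\theta)$ is then rigid subanalytic, and we take $\nu$ from the theorem above. If we remove from $\mathcal S_a$ the points that occur in its description, we are left with a subset of $\Cp$ that is open and countable, hence empty. So $\mathcal S_a$ has at most $\nu$ elements.
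\end{proof}

\end{document}
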